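\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\epsilon}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\coNP}{\mathsf{coNP}}
\newcommand{\AM}{\mathsf{AM}}
\newcommand{\HD}{\mathsf{HerDisc}}
\newcommand{\herdisc}{\operatorname{herdisc}}
\newcommand{\detlb}{\operatorname{detlb}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}

\title{On the Hardness of Approximating Hereditary Discrepancy\\ within Almost Logarithmic Factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

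\begin{document}
\maketitle

\begin{abstract}
Hereditary discrepancy is a basic max-min problem in the second level of the polynomial-time hierarchy. For set systems with at most $N$ sets and $N$ elements it can be approximated within $O(\log^{3/2}N)$ in polynomial time, whereas the known hardness result excludes only factors below $2$. We show that a polylogarithmic loss is unavoidable: for every $\eps>0$, approximating hereditary discrepancy within $(\log N)^{1-\eps}$ is $\NP$-hard.

Specifically, a deterministic polynomial-time reduction turns a Boolean formula into a set system and a number $t$. If the formula is unsatisfiable, every subset of the elements has a two-coloring with imbalance at most $t$ on all sets. If it is satisfiable, some subset has no two-coloring with imbalance at most $(\log N)^{1-\eps}\,t$. The same hardness holds for the largest $\ell_\infty$ covering radius of a lattice generated by part of a given basis.
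\end{abstract}

\section{Introduction}\label{sec:intro}

Let $\cF$ be a family of subsets of a finite set $X$, and put $N=\max(|X|,|\cF|)$. The \emph{hereditary discrepancy} of $\cF$, introduced by Lov\'asz, Spencer and Vesztergombi~\cite{LSV}, is
\[
\herdisc(\cF)=\max_{S\subseteq X}\ \min_{x\in\{-1,1\}^S}\ \max_{F\in\cF}\ \Bigl|\sum_{e\in F\cap S}x_e\Bigr|\enspace.
\]
The statement $\herdisc(\cF)\le t$ says that for every subset there exists a balanced coloring, so deciding it is a problem in $\Pi_2$. Without the outer maximum one gets the ordinary discrepancy, for which it is $\NP$-hard to tell $0$ from $\Omega(\sqrt N)$~\cite{CNN}. The extra quantifier makes approximation much easier. Nikolov, Talwar and Zhang~\cite{NTZ} found a polynomial-time algorithm with a polylogarithmic factor, and Nikolov and Talwar~\cite{NT} lowered the factor to $O(\log^{3/2}N)$ (see also~\cite{MNT}).

Haviv, Regev and Ta-Shma~\cite{HRT} proposed a bounded-occurrence satisfiability problem as a source of inapproximability results for problems of this $\forall\exists$ type. Its main application was the covering radius of lattices in high norms~\cite{HR}, a close relative of hereditary discrepancy. Hardness is also known for the covering radius of codes~\cite{GMR}, for linear discrepancy~\cite{Man,BL}, and for the exact covering radius of Euclidean lattices~\cite{Val}. For hereditary discrepancy, the strongest inapproximability result we know of is due to Austrin, Guruswami and H{\aa}stad~\cite{AGH}, who ruled out factors below $2$. This left open whether a constant-factor approximation exists. Our main result is that it does not, and that the best possible factor is polylogarithmic. We write $\HD[\gamma]$ for the problem of distinguishing $\herdisc(\cF)\le t$ from $\herdisc(\cF)>\gamma t$.

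\begin{theorem}\label{thm:main}
For every constant $\eps>0$, the problem $\HD[(\log N)^{1-\eps}]$ is $\coNP$-hard under deterministic polynomial-time many-one reductions. In particular, unless $\mathsf{P}=\NP$, the hereditary discrepancy of a set system cannot be approximated within $(\log N)^{1-\eps}$ in polynomial time.
\end{theorem}

The theorem is about set systems, that is, matrices of zeros and ones, and so it covers real matrices as well. It also shows that small hereditary discrepancy has no short certificates, even with a slack of $(\log N)^{1-\eps}$, unless $\NP=\coNP$. We do not prove $\Pi_2$-hardness, and we do not determine the best exponent of $\log N$, which now lies between $1$ and $3/2$.

The proof combines three ideas. The first comes from examples of Hoffman and P\'alv\"olgyi (see~\cite{Mat,Pal}). If the elements are arranged in $L$ levels of geometrically growing size, and each set takes a piece from every level, then the imbalances of the levels can be forced to add up. A system of polynomial size has room for almost $\log N$ levels.

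The second idea, which is the main one, makes this addition depend on a hard instance. As in~\cite{HRT}, the difficulty is that the universal player, who here chooses $S$, cannot be made to behave consistently. We therefore arrange for every inconsistency to help the opponent. Each level consists of many copies of the vertices of a graph. Whenever two vertices are adjacent, the elements of one are inserted into a few small sets that belong to the other on earlier levels. These insertions are too sparse to create discrepancy. But later levels are much larger, so if $S$ contains many of the inserted elements, then a slight bias in their colors cancels the imbalance of the earlier vertex. If the graph has a large independent set, one can choose $S$ so that nothing is canceled, and all levels contribute. Otherwise, on all but a constant number of levels, the part of $S$ that cannot be canceled is sparse.

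The third idea is to make sparse parts cheap. This is necessary because every graph has small independent sets. We combine the vertices of a level using an expanding family of blocks, and bound the cost of a sparse part by the partial coloring method~\cite{Spe,LM}.

Section~\ref{sec:prelim} collects the tools, and Section~\ref{sec:main} proves Theorem~\ref{thm:main}. Section~\ref{sec:factor} discusses how far the factor could be raised. Section~\ref{sec:lattices} carries the result over to covering radii.

\section{Preliminaries}\label{sec:prelim}

Logarithms are to base $2$, and $\|\cdot\|$ is the Euclidean norm. The \emph{density} of a subset is its size divided by the size of the ambient set. For a vector $y$ and a set $B$ of coordinates we write $y(B)=\sum_{i\in B}y_i$. Families of sets may contain repetitions.

\subsection{The gap problem and a PCP theorem}

\begin{definition}[{$\HD[\gamma]$}]
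Let $\gamma=\gamma(N)\geq 1$. An instance is a set system $(X,\cF)$, given by its incidence matrix, and a positive integer $t$. In $\mathsf{YES}$ instances $\herdisc(\cF)\le t$. In $\mathsf{NO}$ instances $\herdisc(\cF)>\gamma t$.
\end{definition}

Our reduction starts from a PCP with few free bits.

\begin{theorem}[Samorodnitsky and Trevisan~\cite{ST}]\label{thm:pcp}
For every integer $h\ge 2$, satisfiability has a polynomial-time verifier with the following properties. It uses logarithmically many random bits and reads at most $h^2+2h$ bits of the proof, nonadaptively. For each random string it accepts at most $2^{2h}$ assignments to these bits. A satisfiable formula has a proof that is accepted with probability at least $1/2$. For an unsatisfiable formula, every proof is accepted with probability at most $2^{1-h^2}$.
\end{theorem}

\subsection{Expanders, blocks and spreading matrices}

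A \emph{$\lambda$-expander} is a regular undirected multigraph whose random-walk matrix has norm at most $\lambda$ on the vectors of sum zero. The following facts are standard; see~\cite{HLW,AFWZ}. The lower bound in (c) follows from the inequality of Blakley and Roy~\cite{BR}.

\begin{lemma}\label{lem:exp}
For $0<\lambda\le 1/2$ there is an integer $g(\lambda)$, with $\lambda^{-2}\le g(\lambda)\le\lambda^{-O(1)}$, such that for every $n$ a $\lambda$-expander of degree $g(\lambda)$ on $n$ vertices can be constructed in time polynomial in $n$ and $1/\lambda$. Every $\lambda$-expander has the following properties.
\begin{enumerate}
\item[(a)] If $\xi$ is a real function on the vertices, then the average of $\xi$ over the neighbors of a random vertex has the same mean as $\xi$, and its variance is at most $\lambda^2\operatorname{Var}\xi$.
\item[(b)] Two sets of densities $\mu,\mu'$ with $\mu\mu'>\lambda^2$ are joined by an edge.
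\item[(c)] The fraction of walks on $r$ vertices that stay inside a given set of density $\mu$ is at most $(\mu+\lambda)^{r-1}$. If $\mu\ge\lambda$, it is at least $\mu(\mu-\lambda)^{r-1}$.
\end{enumerate}
\end{lemma}

We need families of sets that preserve Euclidean norms, in which the size of a set can stay fixed while the ground set grows. They come from the usual construction of partial spreads.

\begin{lemma}\label{lem:blocks}
Let $k,n\geq 2$ be powers of two with $k^{3/2}\le n\le k^2$. One can construct in time polynomial in $n$ a family $\cB$ of $3n$ subsets of $\{1,\dots,n\}$, called \emph{blocks}, each of size $k$, such that
\[
\sum_{B\in\cB}y(B)^2\ge k\|y\|^2\quad\text{for all } y\in\R^n,
\qquad
\sum_{B\in\cB}y(B)^2\le 3k\|y\|^2\quad\text{if }\sum_iy_i=0\enspace.
\]
\end{lemma}

\begin{proof}
Write $n=2^a$ and $n/k=2^b$, so that $2b\le a\le 3b$, and identify the ground set with $\F_2^a$. Cover the $a$ coordinates by three sets $I$ of size $b$. For each $I$, identify the vectors on the other $a-b$ coordinates with the field $\F_k$, and fix an injective linear map $\iota:\F_2^I\to\F_k$. For $s\in\F_k$ define the subspace
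\[
\Lambda_{I,s}=\{(v,s\cdot\iota(v)):v\in\F_2^I\}\subseteq\F_2^a\enspace.
\]
A vector that is nonzero on $I$ lies in $\Lambda_{I,s}$ for exactly one $s$. A nonzero vector that vanishes on $I$ lies in none of them. Hence each nonzero vector lies in at least one and at most three of the $3k$ subspaces.

Let $\cB$ consist of all cosets of all the spaces $\Lambda_{I,s}^\perp$. These are $3n$ sets of size $k$. The sum of $y(B)^2$ over the cosets of $\Lambda^\perp$ equals $k\sum_{\chi\in\Lambda}\hat y(\chi)^2$, where $\hat y$ is the orthonormal Fourier transform. Both inequalities now follow from Parseval's identity.
\end{proof}

We also need a matrix of zeros and ones that is nearly square and whose output is large on average. The use of tensor powers for this purpose is taken from Indyk and Szarek~\cite{IS}.

\begin{lemma}\label{lem:spread}
For every $0<\kappa<1$ there is an integer $K_0\geq 2$ with the following property. For every power $K$ of $K_0$ one can construct, in time polynomial in $K$, a matrix $M\in\{0,1\}^{P\times K}$ such that $P$ is a power of two, $K\le P\le 2K^{1+\kappa}$, and
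\[
\frac1P\|Mx\|_1\ge\frac12K^{-\kappa}\|x\|\qquad\text{for all }x\in\R^K\enspace.
\]
\end{lemma}

\begin{proof}
Let $K_0$ be a large power of two, and choose $P_0=K_0\cdot2^{\lfloor\kappa\log K_0\rfloor}$ independent uniform rows $v\in\{-1,1\}^{K_0}$. For a unit vector $x$, the Paley--Zygmund inequality gives $\Pr[|\langle v,x\rangle|\ge1/2]\ge3/16$. So, except with probability $e^{-\Omega(P_0)}$, the average of $|\langle v,x\rangle|$ over the rows is at least $1/16$. The unit sphere has a $1/(32\sqrt{K_0})$-net of size $e^{O(K_0\log K_0)}$. By the union bound there is a fixed sign matrix whose rows satisfy $\Ex_v|\langle v,x\rangle|\ge\|x\|/32$ for all $x$. We may assume $K_0^\kappa\ge32$.

Such constants multiply under tensor products. Indeed, suppose two matrices with rows $v$ and $v'$ have constants $c$ and $c'$, and let $Y$ be a matrix with columns $Y_i$. By convexity of the norm,
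\[
\Ex_v\Ex_{v'}|v^TYv'|\ge c'\,\Ex_v\|v^TY\|\ge c'\Bigl(\sum_i\bigl(\Ex_v|\langle v,Y_i\rangle|\bigr)^2\Bigr)^{1/2}\ge cc'\Bigl(\sum_i\|Y_i\|^2\Bigr)^{1/2}\enspace.
\]
So for $K=K_0^j$ the $j$th tensor power has constant at least $32^{-j}\ge K^{-\kappa}$, and it has between $K$ and $K^{1+\kappa}$ rows. To obtain $M$, replace each row by the indicator of its positive entries and the indicator of its negative entries.
\end{proof}

\subsection{Partial colorings}

We use the partial coloring theorem of Lovett and Meka. The form below follows from theirs by letting the accuracy parameter tend to zero.

\begin{theorem}[\cite{LM}]\label{thm:LM}
Let $z\in[-1,1]^n$ and $v_1,\dots,v_m\in\R^n$. Let $c_1,\dots,c_m\ge0$ satisfy $\sum_j\exp(-c_j^2/16)\le n/16$. Then there is $z'\in[-1,1]^n$, with at least $n/2$ coordinates in $\{-1,1\}$, such that $|\langle v_j,z'-z\rangle|\le c_j\|v_j\|$ for all $j$.
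\end{theorem}

The next lemma applies it to two kinds of constraints at once. The first kind is handled by avoiding the top singular directions, a known device (see, for example,~\cite{Lar}). The second is handled as in Spencer's theorem~\cite{Spe}.

\begin{lemma}\label{lem:round}
Let $b_e$ $(e\in E)$ be vectors of norm at most $1$, and let $\cU$ be a collection of vectors of norm at most $1$ in the same space. Let $\cS$ be a family of at most $m$ subsets of $E$. Let $a$ and $R\ge2$ satisfy $|E|\le a\le m\le R$ and $|\cU|\le R$. Suppose $s,s'\ge0$ are such that for every $D\subseteq E$, all but at most $|D|/64$ of the sets $F\in\cS$ satisfy $|F\cap D|\le s|D|+s'$. Then for every $z\in[-1,1]^E$ there is $d\in\R^E$ such that $z+d\in\{-1,1\}^E$ and
\begin{align*}
\Bigl|\Bigl\langle u,\sum_{e\in E}d_eb_e\Bigr\rangle\Bigr|&=O(\log^{3/2}R)&&\text{for all }u\in\cU,\\
|d(F)|&=O\Bigl(\sqrt{sa\log(2m/a)}+\sqrt{s'}\,\log^{3/2}R\Bigr)&&\text{for all }F\in\cS.
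\end{align*}
\end{lemma}

\begin{proof}
We proceed in rounds. Let $D\neq\emptyset$ be the set of coordinates of the current vector that are not yet $\pm1$. The matrix $Y$ with columns $b_e$ $(e\in D)$ has squared Frobenius norm at most $|D|$, so at most $|D|/64$ of its singular values exceed $8$. Let $Y'$ be obtained from $Y$ by setting these singular values to zero. Apply Theorem~\ref{thm:LM} on $D$ to the following vectors.
\begin{itemize}
\item With $c_j=0$: the right singular vectors whose singular value exceeds $8$, and the indicators of the exceptional sets $F\cap D$.
\item With $c_j=4\sqrt{\ln(64R)}$: the vectors $(Y')^Tu$ for $u\in\cU$. They have norm at most $8$.
\item With $c_j=4\sqrt{\ln(64m/|D|)}$: the indicators of the other sets $F\cap D$.
\end{itemize}
The three groups contribute at most $|D|/32$, $1/64$ and $|D|/64$ to $\sum_j\exp(-c_j^2/16)$, so the theorem applies. The matrices $Y$ and $Y'$ agree on the resulting increment. Hence the round contributes $O(\sqrt{\log R})$ to each inner product with $u\in\cU$. To each $d(F)$ it contributes
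\[
O\Bigl(\sqrt{s|D|\ln(64m/|D|)}+\sqrt{s'\log R}\Bigr)\enspace.
\]
After $i$ rounds we have $|D|\le 2^{-i}a$, so there are $O(\log R)$ rounds. The function $y\mapsto y\ln(64m/y)$ is increasing on $(0,m]$. Summing over the rounds gives both bounds.
\end{proof}

\section{Hardness of approximation for $\HD$}\label{sec:main}

We now prove Theorem~\ref{thm:main}. Fix a rational $0<\eps<1/4$. We obtain the factor $(\log N)^{1-4\eps}$, which suffices since $\eps$ is arbitrary. Constants hidden in $O(\cdot)$ may depend on $\eps$. The number of levels is denoted by $L$. It is assumed to be large in terms of $\eps$, and we put
\[
\delta=L^{-3}\enspace.
\]
There are three steps.

\begin{description}
\item[Step 1:] We turn a formula into a graph of degree $L^{O(1)}$. Either the graph has a large independent set, or among any $L$ mutually nonadjacent vertex sets only $O(1)$ have density above $\delta$.
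\item[Step 2:] We build the ground set and a collection of auxiliary sets, called ports. We show that the edges of the graph allow the values of ports to be canceled.
\item[Step 3:] We assemble the sets of $\cF$ from the ports and bound the hereditary discrepancy in both cases.
\end{description}

\subsection{Step 1}

This step uses known tools: the graph of Feige et al.~\cite{FGLSS}, sparsification by expanders as in~\cite{PY,Tre}, and derandomized graph products~\cite{AFWZ}.

\begin{lemma}\label{lem:graph}
There are an integer $c=c(\eps)$ and a polynomial-time algorithm that maps a formula $\Psi$ to an integer $L$, exceeding any prescribed constant, and a graph $G$ on a vertex set $W$, with loops allowed. The size $|W|=2^{\Theta(L\log L)}$ is a power of two, every vertex has at most $L^c$ neighbors, and the following hold.
\begin{enumerate}
\item[(a)] Suppose $\Psi$ is unsatisfiable. Let $W_1,\dots,W_L\subseteq W$ be such that for $\ell\ne\ell'$ no vertex of $W_\ell$ is adjacent to a vertex of $W_{\ell'}$. Then all but at most $c$ of these sets have density at most $\delta$.
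\item[(b)] If $\Psi$ is satisfiable, then some set of density at least $L^{-\eps}$ spans no edge and no loop.
\end{enumerate}
\end{lemma}

\paragraph{The reduction:}
Choose $h\ge4$ with $3(2h+2)/(h^2-5)<\eps$, and set $\theta=2^{-2h-1}$ and $\sigma=2^{3-h^2}$. We first construct a graph $H$ of constant degree. Let $Q$ be the number of random strings of the verifier in Theorem~\ref{thm:pcp}. A vertex of $H$ is a random string together with an accepted assignment to the positions it reads. The number $n_0$ of vertices is at most $2^{2h}Q$. We may assume $n_0\ge Q/2$; otherwise $\Psi$ is unsatisfiable and we let $H$ be a clique on $1/\sigma$ vertices.

Put $\eta=2^{-h^2}/(h^2+2h)$. For each position of the proof, place an $\eta$-expander on the vertices that read it, and keep those edges whose endpoints give the position different values.

If $\Psi$ is satisfiable, the vertices that agree with a good proof form an independent set of density at least $\theta$. Suppose $\Psi$ is unsatisfiable, and let $I$ be an independent set. By Lemma~\ref{lem:exp}(b), each position has a value such that the vertices of $I$ giving it that value make up at most an $\eta$ fraction of the vertices that read it. Delete these vertices from $I$, for all positions. This deletes at most $2^{-h^2}n_0$ vertices. The remaining ones agree with a single proof, so there are at most $2^{1-h^2}Q$ of them. Thus $I$ has density at most $\sigma$.

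By taking disjoint copies of $H$ we may assume that $n_0$ is large. Let $L=\lceil\log n_0/\log\log n_0\rceil$, and let $r$ be the least integer with $(3\sigma)^{r-1}\le\delta/2$. Then
\[
r\le2+\frac{1+3\log L}{h^2-5}\enspace.
\]
Place a $\sigma$-expander on the vertex set of $H$. Let $W$ be the list of all walks on $r$ vertices in this expander, each listed once or twice so that $|W|$ is a power of two. The repetitions change densities by a factor of at most $2$. Two walks are adjacent in $G$ if a vertex of one is adjacent in $H$ to a vertex of the other.

\paragraph{Correctness:}
A vertex of $H$ lies on $2^{O(r)}=L^{O(1)}$ walks. Hence $G$ has degree $L^{O(1)}$ and $|W|=2^{\Theta(L\log L)}$.

For (b), take the walks inside an independent set of $H$ of density at least $\theta$. Since $\sigma\le\theta/2$, Lemma~\ref{lem:exp}(c) shows that their density is at least $(\theta/2)^r/2$. By the choice of $h$, this is at least $L^{-\eps}$.

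For (a), let $T_\ell$ be the set of vertices of $H$ visited by the walks in $W_\ell$. For $\ell\ne\ell'$, no edge of $H$ joins $T_\ell$ to $T_{\ell'}$. So the vertices that lie in two or more of these sets form an independent set, and there are at most $\sigma n_0$ of them. If $j$ of the sets have density above $2\sigma$, then summing their sizes gives $2\sigma j\le1+\sigma j$, that is, $j\le1/\sigma$. For every other $\ell$, Lemma~\ref{lem:exp}(c) bounds the density of $W_\ell$ by $2(3\sigma)^{r-1}\le\delta$. This proves Lemma~\ref{lem:graph}.

\subsection{Step 2}

\paragraph{Parameters:}
Let $g=g(L^{-9})$ and $\Delta=L^{c+1}g$. Then $L^{18}\le\Delta\le L^{c'}$ for an integer $c'=c'(\eps)$. Apply Lemma~\ref{lem:spread} with $\kappa=\eps/(5c')$, and let $K$ be the least power of $K_0$ that is at least $\Delta^4$. For large $L$ we have $2K^\kappa\le L^\eps$, so the $P\times K$ matrix $M$ satisfies
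\begin{equation}\label{eq:params}
\Delta^4\le K\le P\le LK\qquad\text{and}\qquad\frac1P\|Mx\|_1\ge L^{-\eps}\|x\|\enspace.
\end{equation}
In particular, $\Delta$ and $1/\delta$ are at most $P^{1/4}$. Define the following powers of two:
\[
q=P^4,\qquad k=|W|^2q^{4L},\qquad n_\ell=k^2q^{-2(L-\ell)}\quad(1\le\ell\le L)\enspace.
\]
Note that $k^{3/2}\le n_\ell\le k^2$. Also, $K$, $P$ and $q$ are polynomial in $L$, while $k=2^{\Theta(L\log L)}$.

\paragraph{Cells:}
Level $\ell$ consists of $n_\ell$ \emph{cells}, split evenly into \emph{groups} $(\ell,w)$, one for each $w\in W$. Every cell has $K$ elements of its own, and the ground set $X$ consists of all these elements. Every cell $i$ also has $P$ \emph{ports} $(i,p)$, and we call $p$ the \emph{index} of the port. Each port will be a subset of $X$.

Name the cells of a group by the bit strings of length $\log(n_\ell/|W|)$. Name a port by the name of its cell followed by the $\log P$ bits of its index. Regard the last $\log q$ bits of a port name as an element of the field $\F_q$, and let $Z_\ell$ be the set of possible remaining prefixes. In this way the ports of a group on level $\ell$ are identified with $Z_\ell\times\F_q$. The index of a port depends only on its field coordinate, and a uniform field coordinate gives a uniform index. Fix an $L^{-9}$-expander of degree $g$ on each $Z_\ell$.

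\paragraph{Targets:}
Consider a group $(\ell',w')$. Its \emph{slots} are the triples $(\ell,w,j)$ such that $\ell<\ell'$, the vertex $w$ is adjacent to $w'$ in $G$, and $1\le j\le g$. There are at most $\Delta$ slots. Label them with distinct elements $\tau\in\F_q$.

Let $i$ be a cell of this group, and read the last $2\log q$ bits of its name as a pair $(\alpha,\beta)\in\F_q^2$. For $\ell<\ell'$, let $z_\ell\in Z_\ell$ be the first $\log|Z_\ell|$ bits of its name. Since $n_{\ell'}\ge q^2n_\ell$, these bits do not overlap $(\alpha,\beta)$. The \emph{candidate} of $i$ in the slot $(\ell,w,j)$ with label $\tau$ is the port
\[
\bigl(\text{the $j$th neighbor of }z_\ell,\ \alpha+\tau\beta\bigr)
\]
of the group $(\ell,w)$. For a random cell of the group, the field coordinates of the candidates are uniform and pairwise independent. This remains true after fixing all bits of the name other than $(\alpha,\beta)$.

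A cell is \emph{proper} if its candidates in different slots have different indices. At most a $\Delta^2/P\le\delta/4$ fraction of the cells of a group are improper. The \emph{targets} of a proper cell are its candidates. An improper cell has no targets.

\paragraph{Ports:}
The port $(i,p)$ contains elements of two kinds.
\begin{enumerate}
\item \textbf{Own elements:} if no target of $i$ has index $p$, the elements of $i$ selected by row $p$ of $M$. Otherwise the port has no own elements.
\item \textbf{Inserted elements:} all elements of all cells that have $(i,p)$ as a target.
\end{enumerate}
By construction, \emph{ports with the same index are pairwise disjoint}. In particular, an element lies in at most $P$ ports. Let $A$ be the incidence matrix with a row for each port and a column $A_e$ for each element $e$. We write $\one_\pi$ and $\one_e$ for standard basis vectors.

\paragraph{Cancellation:}
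Fix $S\subseteq X$. A cell is \emph{occupied} if one of its $K$ elements is in $S$. A group is \emph{heavy} if at least a $\delta$ fraction of its cells are occupied. A port $\pi$ on level $\ell$ is \emph{served} if there is a vector $\phi_\pi\in\R^X$, supported on elements of $S$ on levels greater than $\ell$, such that
\begin{equation}\label{eq:served}
\|A\phi_\pi-\one_\pi\|\le\frac1P\qquad\text{and}\qquad\|\phi_\pi\|\le\frac1{2P^{3/2}}\enspace.
\end{equation}
Thus a small change on later levels moves the value of $\pi$ by about one and hardly moves anything else. A cell is \emph{cancelable} if at most $L^{-11}P$ of its ports are not served.

\begin{claim}\label{claim:cancel}
Suppose that $w$ is adjacent to $w'$, that $\ell<\ell'$, and that the group $(\ell',w')$ is heavy. Then all but at most a $\delta$ fraction of the cells of the group $(\ell,w)$ are cancelable.
\end{claim}

\begin{proof}
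Choose a uniform cell $i$ in the group $(\ell',w')$ and a uniform $j\in\{1,\dots,g\}$. Let $\pi(i,j)$ be the candidate of $i$ in the slot $(\ell,w,j)$. Since the expander is regular, $\pi(i,j)$ is a uniform port of the group $(\ell,w)$. Let $\mathcal E$ be the event that $i$ is occupied and proper, so that $\Pr[\mathcal E]\ge3\delta/4$. Call a port $\pi$ of the group $(\ell,w)$ \emph{good} if
\[
\Pr[\mathcal E\mid\pi(i,j)=\pi]\ge\delta/4\enspace,
\]
and \emph{bad} otherwise. We show that good ports are served, and that the density $\mu$ of bad ports is less than $L^{-14}=\delta L^{-11}$. The claim then follows from Markov's inequality.

Let $\pi$ be good. Condition on $\pi(i,j)=\pi$, on $j$, and on all bits of the name of $i$ other than $(\alpha,\beta)$. Then $(\alpha,\beta)$ is uniform among the $q$ solutions of one linear equation, and the candidate in every other slot has a uniform field coordinate. Therefore, given only that $\pi(i,j)=\pi$, each particular cell has probability at most $1/q$, and each port other than $\pi$ is a candidate of $i$ with probability at most $\Delta/q$. Conditioning on $\mathcal E$ as well multiplies these bounds by at most $4/\delta$.

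Fix one element of $S$ in every occupied cell. Let $\phi_\pi$ be the distribution of the element fixed in $i$, given $\pi(i,j)=\pi$ and $\mathcal E$. The entry of $A\phi_\pi$ at $\pi$ is $1$. Any other port that contains the random element is either a target of $i$ or a port of $i$, so all other entries are at most $4\Delta/(\delta q)$. The entries are nonnegative and sum to at most $P$. Hence
\[
\|A\phi_\pi-\one_\pi\|^2\le\frac{4\Delta P}{\delta q}\le4P^{-5/2}\qquad\text{and}\qquad\|\phi_\pi\|^2\le\frac4{\delta q}\le4P^{-15/4}\enspace,
\]
which gives~\eqref{eq:served}.

Now suppose that $\mu\ge L^{-14}$. For $z\in Z_\ell$ let $\xi(z)$ be the fraction of bad ports in $\{z\}\times\F_q$. The function $\xi$ has mean $\mu$ and variance at most $\mu$. By Lemma~\ref{lem:exp}(a) and Chebyshev's inequality, the average of $\xi$ over the neighbors of $z_\ell$ is at least $3\mu/4$, except with probability $16L^{-18}/\mu$. For such a $z_\ell$, the number of $j$ for which $\pi(i,j)$ is bad is a sum of pairwise independent indicators, and its mean is at least $3\mu g/4$. So it is at least $\mu g/2$, except with probability $12/(\mu g)$. Since $g\ge L^{18}$, the two exceptions together have probability at most $28L^{-4}\le\delta/4$. It follows that
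\[
\Pr[\mathcal E\text{ holds and }\pi(i,j)\text{ is bad}]\ge\Bigl(\frac{3\delta}4-\frac\delta4\Bigr)\frac\mu2=\frac{\delta\mu}4\enspace.
\]
By the definition of a bad port, this probability is less than $\delta\mu/4$, a contradiction.
\end{proof}

\subsection{Step 3}

\subsubsection{The reduction}

For each level $\ell$, Lemma~\ref{lem:blocks} gives a family $\cB_\ell$ of $3n_\ell$ blocks, each consisting of $k$ cells of that level. There are too many ways to choose a block on every level, so we choose them along a walk. Take an $L^{-3}$-expander on a set $\Omega$ of size $3k^2$. For each $\ell$ fix a map $B_\ell:\Omega\to\cB_\ell$ all of whose fibers have the same size.

For every index $p$, every $J\subseteq\{1,\dots,L\}$ and every walk $\omega_1,\dots,\omega_L$ in this expander, put into $\cF$ the set
\begin{equation}\label{eq:sets}
F=\bigcup_{\ell\in J}\ \bigcup_{i\in B_\ell(\omega_\ell)}(i,p)\enspace.
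\end{equation}
The ports in~\eqref{eq:sets} have the same index, so they are disjoint. If $u_F$ is the indicator vector of this collection of ports, then
\begin{equation}\label{eq:factor}
x(F)=\langle u_F,Ax\rangle\quad\text{for all }x\in\R^X,\qquad\text{and}\qquad\|u_F\|\le\sqrt{Lk}\enspace.
\end{equation}

There are at most $LKk^2$ elements and $P\cdot2^L\cdot3k^2\cdot g(L^{-3})^{L-1}$ sets. Hence $N\le2^{O(L\log L)}=|W|^{O(1)}$, and the construction takes polynomial time. The threshold is
\[
t=\bigl\lceil L^\eps\sqrt{kK}\,\bigr\rceil\enspace.
\]

\subsubsection{Completeness}

Assume that $\Psi$ is unsatisfiable, and fix $S\subseteq X$. We find a coloring of $S$ whose imbalance on every set is $O(\sqrt{kK\log L})$, which is at most $t$. Let $S_\ell$ be the part of $S$ on level $\ell$, and let $U_\ell\subseteq S_\ell$ consist of the elements whose cell is not cancelable.

\begin{claim}\label{claim:sparse}
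For all but at most $c$ levels $\ell$ we have $|U_\ell|\le2\delta n_\ell K$.
\end{claim}

\begin{proof}
Let $W_\ell$ be the set of $w\in W$ such that $(\ell,w)$ is heavy, but there is no heavy group $(\ell',w')$ with $\ell'>\ell$ and $w'$ adjacent to $w$. These sets satisfy the hypothesis of Lemma~\ref{lem:graph}(a), so all but at most $c$ of them have density at most $\delta$. If $w\notin W_\ell$, then either $(\ell,w)$ is not heavy or Claim~\ref{claim:cancel} applies to it. In both cases at most a $\delta$ fraction of its cells contain an element of $U_\ell$.
\end{proof}

Next we attach to every $e\in S$ a correction $f_e\in\R^X$ and split the corrected column as
\begin{equation}\label{eq:split}
A_e-Af_e=o_e+r_e\enspace.
\end{equation}
Let $i$ be the cell of $e$.
\begin{itemize}
\item If $i$ is not cancelable, let $f_e=0$, and let $o_e$ be the indicator of the ports of $i$ that contain $e$. Then $r_e$ is the indicator of the targets of $i$.
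\item If $i$ is cancelable, let $o_e=0$, and let $f_e$ be the sum of $\phi_\pi$ over the served ports $\pi$ of $i$ that contain $e$. By~\eqref{eq:served}, the vector $r_e$ is within distance $1$ of the indicator of the remaining ports that contain $e$. These are targets of $i$ and unserved ports of $i$.
\end{itemize}
In both cases $f_e$ is supported on elements of $S$ on later levels, and~\eqref{eq:params} and~\eqref{eq:served} give
\[
\|f_e\|\le\frac1{2\sqrt P}\qquad\text{and}\qquad\|r_e\|\le\sqrt{\Delta+L^{-11}P}+1\le\rho,\quad\text{where }\rho=\frac{2\sqrt K}{L^5}\enspace.
\]

The following claim rounds one level. Put $\mu_\ell=2\delta$ for the levels that satisfy the bound in Claim~\ref{claim:sparse}, and $\mu_\ell=1$ for the others.

\begin{claim}\label{claim:level}
For every level $\ell$ and every $z\in[-1,1]^{S_\ell}$ there is $d\in\R^{S_\ell}$ such that $z+d\in\{-1,1\}^{S_\ell}$, every entry of $\sum_{e\in S_\ell}d_ef_e$ has absolute value at most $1/L$, and for all $F\in\cF$,
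\[
\Bigl|\Bigl\langle u_F,\sum_{e\in S_\ell}d_e(o_e+r_e)\Bigr\rangle\Bigr|=O\Bigl(\sqrt{\mu_\ell\,kK\log L}+\frac{\sqrt{kK}}L\Bigr)\enspace.
\]
\end{claim}

\begin{proof}
We apply Lemma~\ref{lem:round} twice, to $E=S_\ell\setminus U_\ell$ and to $E=U_\ell$. Both times we take $R=2^{L^2}$ and
\[
b_e=\bigl(r_e/(2\rho),\ \sqrt P\,f_e\bigr)\enspace,
\]
and $\cU$ consists of the vectors $(u_F/\sqrt{Lk},\,0)$ for $F\in\cF$ and $(0,\one_e)$ for $e\in X$. All these vectors have norm at most $1$. In the first application $\cS$ is empty.

In the second application, $\cS$ has one set for each block $B\in\cB_\ell$ and each index $p$. This set consists of the elements of $U_\ell$ that are own elements of a port $(i,p)$ with $i\in B$. We take
\[
m=3n_\ell P,\qquad a=\mu_\ell n_\ell K,\qquad s=k/n_\ell,\qquad s'=14\sqrt{kKP}\enspace.
\]
To check the hypothesis of the lemma, let $D\subseteq U_\ell$. Let $y_i\le K$ be the number of elements of $D$ in cell $i$, and let $y'_i=y_i-|D|/n_\ell$. The set associated with $(B,p)$ meets $D$ in at most $y(B)=s|D|+y'(B)$ elements. By Lemma~\ref{lem:blocks},
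\[
\sum_{B\in\cB_\ell}y'(B)^2\le3k\|y'\|^2\le3k\|y\|^2\le3kK|D|\enspace.
\]
So the number of pairs $(B,p)$ with $y'(B)>s'$ is at most $3kKP|D|/(s')^2\le|D|/64$, as needed.

Let $d$ combine the two resulting vectors. Since $\log^{3/2}R=L^3$, the entries of $\sum_ed_ef_e$ are $O(L^3/\sqrt P)$, which is at most $1/L$. Moreover,
\[
\Bigl|\Bigl\langle u_F,\sum_ed_er_e\Bigr\rangle\Bigr|=O\bigl(\rho\sqrt{Lk}\cdot L^3\bigr)=O\bigl(\sqrt{kK}/L\bigr)\enspace.
\]
Finally, let $F$ be as in~\eqref{eq:sets}. The inner product $\langle u_F,\sum_ed_eo_e\rangle$ is zero if $\ell\notin J$, and otherwise it is the sum of $d$ over a single set of $\cS$. We have $sa=\mu_\ell kK$ and $2m/a\le6L/\mu_\ell\le 3L^4$. So this sum is
\[
O\Bigl(\sqrt{\mu_\ell\,kK\log L}+(kKP)^{1/4}L^3\Bigr)\enspace.
\]
The last term is $O(\sqrt{kK}/L)$, because $k$ exceeds every fixed power of $L$.
\end{proof}

We now color the levels in increasing order. Start with $x=0\in\R^X$. At stage $\ell$, apply Claim~\ref{claim:level} with $z$ equal to the restriction of the current $x$ to $S_\ell$, and add
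\[
\sum_{e\in S_\ell}d_e(\one_e-f_e)
\]
to $x$. Each earlier stage has changed each coordinate in $S_\ell$ by at most $1/L$, so $z$ does lie in $[-1,1]^{S_\ell}$. After stage $\ell$ the coordinates in $S_\ell$ are $\pm1$, and later stages leave them alone. Coordinates outside $S$ remain zero. The final $x$ is therefore a coloring of $S$.

By~\eqref{eq:split} we have $Ax=\sum_{e\in S}d_e(o_e+r_e)$. Using~\eqref{eq:factor} and summing the bounds of Claim~\ref{claim:level}, we get for every $F\in\cF$
\[
|x(F)|=O\Bigl(\bigl(c+L\sqrt{2\delta}\bigr)\sqrt{kK\log L}+\sqrt{kK}\Bigr)=O\bigl(\sqrt{kK\log L}\bigr)\enspace.
\]
Thus $\herdisc(\cF)\le t$.

\subsubsection{Soundness}

Assume that $\Psi$ is satisfiable. Let $I\subseteq W$ be the set given by Lemma~\ref{lem:graph}(b). Call a cell \emph{chosen} if it belongs to a group $(\ell,w)$ with $w\in I$, and let $S$ consist of all elements of all chosen cells. Put
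\[
T=\tfrac14L^{1-2\eps}\sqrt{kK}\enspace.
\]
With Section~\ref{sec:lattices} in mind, we allow more general vectors than colorings.

\begin{claim}\label{claim:sound}
If $x\in\R^X$ vanishes outside $S$ and $|x_e|\ge1$ for all $e\in S$, then $|x(F)|\ge T/8$ for some $F\in\cF$.
\end{claim}

\begin{proof}
Let $y_{i,p}$ be the sum of $x$ over the port $(i,p)$. Let $i$ be a chosen cell, and let $x^{(i)}\in\R^K$ be the restriction of $x$ to it, so that $\|x^{(i)}\|\ge\sqrt K$. Since $I$ spans no edge and no loop, no chosen cell has a target among the ports of $i$. Hence $y_{i,p}=(Mx^{(i)})_p$ for all but at most $\Delta$ indices $p$. Every entry of $Mx^{(i)}$ has absolute value at most $\sqrt K\|x^{(i)}\|$. So~\eqref{eq:params} gives
\[
\frac1P\sum_p|y_{i,p}|\ge\Bigl(L^{-\eps}-\frac{\Delta\sqrt K}P\Bigr)\|x^{(i)}\|\ge\frac12L^{-\eps}\sqrt K\enspace.
\]
On every level at least an $L^{-\eps}$ fraction of the cells are chosen. By averaging, there is one index $p$ such that the numbers $y_i=y_{i,p}$ satisfy
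\[
\sum_{\ell=1}^L\frac1{n_\ell}\sum_{i\text{ on level }\ell}|y_i|\ge\frac12L^{1-2\eps}\sqrt K\enspace.
\]
Let $\nu_\ell$ be the root mean square of $y(B)$ over $B\in\cB_\ell$. By Lemma~\ref{lem:blocks} and the Cauchy--Schwarz inequality, $\nu_\ell$ is at least $\sqrt{k/3}$ times the average of $|y_i|$ on level $\ell$. Therefore $\sum_\ell\nu_\ell\ge T$.

If some block has $|y(B)|\ge T$, then a set~\eqref{eq:sets} with $|J|=1$ proves the claim. Assume that no block does. The levels with $\nu_\ell\ge T/(2L)$ contribute at least $T/2$ to $\sum_\ell\nu_\ell$. On such a level, the fraction of blocks with $|y(B)|\ge\nu_\ell/2$ is at least
\[
\frac{3\nu_\ell^2}{4T^2}\ge\frac3{16L^2}\enspace,
\]
and at least half of these values have the same sign. Put $\zeta=1/(11L^2)$. After replacing $x$ by $-x$ if necessary, we obtain a set $J$ of levels with $\sum_{\ell\in J}\nu_\ell\ge T/4$, such that for every $\ell\in J$ the set
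\[
\Omega_\ell=\{\omega\in\Omega:\ y(B_\ell(\omega))\ge\nu_\ell/2\}
\]
has density at least $\zeta$. For $\ell\notin J$ let $\Omega_\ell=\Omega$.

There is a walk with $\omega_\ell\in\Omega_\ell$ for all $\ell$. To see this, we show by induction that the possible endpoints of such walks on $\ell$ vertices have density at least $\zeta/2$. This is clear for $\ell=1$. If it holds for $\ell$, then by Lemma~\ref{lem:exp}(b) the vertices adjacent to none of these endpoints have density at most $2L^{-6}/\zeta\le\zeta/2$, so it holds for $\ell+1$. The set $F$ defined by $p$, $J$ and this walk has
\[
x(F)=\sum_{\ell\in J}y(B_\ell(\omega_\ell))\ge\frac T8\enspace.\qedhere
\]
\end{proof}

We conclude that
\[
\herdisc(\cF)\ge\frac T8\ge\frac{L^{1-3\eps}}{64}\,t>(\log N)^{1-4\eps}\,t\enspace,
\]
where the last inequality holds for large $L$ because $\log N=O(L\log L)$. This completes the proof of Theorem~\ref{thm:main}.

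\section{On the approximation factor}\label{sec:factor}

Unless $\mathsf P=\NP$, the algorithm of~\cite{NT} prevents the exponent in Theorem~\ref{thm:main} from being raised above $3/2$. Our construction stops short of exponent $1$, since its gap is bounded by the number of levels. Going beyond exponent $1$ would require proving hardness for a second quantity as well.

Let $\detlb(\cF)$ be the maximum of $|\det D|^{1/j}$ over all $j$ and all $j\times j$ submatrices $D$ of the incidence matrix. By results of Lov\'asz, Spencer and Vesztergombi~\cite{LSV} and of Jiang and Reis~\cite{JR},
\[
\tfrac12\detlb(\cF)\le\herdisc(\cF)\le O(\log N)\cdot\detlb(\cF)\enspace.
\]
A constant-factor approximation of $\detlb$ would therefore approximate hereditary discrepancy within $O(\log N)$, and the exponent in Theorem~\ref{thm:main} would be optimal. We do not know whether such an approximation exists.

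The same inequalities place $\HD[C\log N]$ in $\coNP$ for a suitable constant $C$, since a submatrix with a large determinant certifies a $\mathsf{NO}$ instance. So at this factor the problem is not $\Pi_2$-hard, unless the hierarchy collapses. For large constant factors, Theorem~\ref{thm:main} leaves the problem between $\coNP$ and $\Pi_2$.

\section{Extension to covering radii of lattices}\label{sec:lattices}

For a matrix $V$ with linearly independent columns, let $\mu_\infty(V)$ be the covering radius of the lattice they generate. This is the largest $\ell_\infty$ distance from a point of their span to the lattice. Approximating it within a factor of $2$ is in $\AM$~\cite{GMR}, so that problem is not $\coNP$-hard unless the hierarchy collapses. The situation changes if we ask about all parts of the basis at once. Let $V_S$ be the submatrix of $V$ formed by a set $S$ of columns.

\begin{theorem}\label{thm:lattice}
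For every $\eps>0$ the following problem is $\coNP$-hard. Given a matrix $V\in\{0,1\}^{N\times n}$ of rank $n$ and a number $t>0$, distinguish the case that $\mu_\infty(V_S)\le t$ for all $S$ from the case that $\mu_\infty(V_S)>(\log N)^{1-\eps}\,t$ for some $S$.
\end{theorem}

\begin{proof}
Take the set system of Section~\ref{sec:main} and add all singletons to it. Let $V$ be its incidence matrix, with one column for each element. The singletons make the columns independent, and they do not affect the upper bound $t$ on the hereditary discrepancy.

We use the rounding theorem of~\cite{LSV}: for every $w\in[0,1]^S$ there is $v\in\{0,1\}^S$ such that $\|V_S(w-v)\|_\infty$ is at most twice the hereditary discrepancy. If $\Psi$ is unsatisfiable, this gives $\mu_\infty(V_S)\le2t$ for all $S$.

If $\Psi$ is satisfiable, let $S$ be as in Claim~\ref{claim:sound}, and consider the point $V_S(1/2,\dots,1/2)^T$. Its difference from any lattice point is $V_Sx/2$ for some vector $x$ of odd integers. The claim gives $\mu_\infty(V_S)\ge T/16$. The ratio of the two bounds is $\Omega(L^{1-3\eps})$, and the theorem follows by rescaling $\eps$.
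\end{proof}

\end{document}
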